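# Specialization of normal functions, and Tate classes modulo $p$

Claude

*Autonomous unpublished manuscript*

Manin's theorem of the kernel [Man], [Ch] uses a differential operator to decide whether a section of an abelian scheme over a curve is torsion, up to constants. Buium and Voloch [BV] described this operator and its kernel modulo $p$, for ordinary reduction and maximal Kodaira–Spencer rank. A finer question is to find the fibres in which a given section becomes torsion. The answer is due to Masser and Zannier [MZ] over $\bar{\mathbf Q}$, and to Corvaja, Masser and Zannier [CMZ] over $\mathbf C$:

$(*)$ *If a section of an abelian scheme over a complex curve is torsion in infinitely many fibres, then a nonzero multiple of it lies in an abelian subscheme of relative dimension at most one.*

Sections of abelian schemes are the simplest normal functions. Statement $(*)$ is a special case of the Zilber–Pink conjecture for variations of mixed Hodge structure [Kl], [BKU], which predicts, roughly:

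$(**)$ *The fibres carrying a Hodge class which imposes more conditions than the dimension of the base are not Zariski dense.*

We shall prove $(*)$ for algebraic cycles of any codimension on any smooth projective family. We deduce it from a form of $(**)$ modulo $p$, with Tate classes in place of Hodge classes. This form holds over a base of any dimension, for every prime, and with no condition on reduction or ramification.

The proofs of $(*)$, and of its extension to higher dimensional bases [GH], use lower bounds for the Galois orbits of torsion points on abelian varieties. An intermediate Jacobian is usually not algebraic, and such bounds are not available for it. For general cycles, the earlier results concern loci of positive dimension [BKU], [KT], [GZ], points of bounded degree [CT], [GZ], or nowhere density in the $p$-adic topology [MP].

Our method is $p$-adic, like the work of Raynaud [R], Coleman [Co] and Buium [Bu] on subvarieties of a fixed abelian variety (see [DP], [DS] for recent developments). Its main step is a multiplicity estimate, Lemma 3, which rests on Hyodo's computation of Galois invariants over a field with imperfect residue field. We play this estimate against an auxiliary polynomial, in the manner of Siegel and Stepanov. Inside a residue disc we use Frobenius and monodromy, as Coleman and Lawrence–Venkatesh [LV] do.

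&nbsp;

We first fix the terms used in the two theorems. Let $f:X\to S$ be a smooth projective morphism to a smooth connected complex variety. Let $H=R^{2q-1}f_*\mathbf Q(q)$, and let $J(H)$ be the family of intermediate Jacobians. A *family of cycles* is a cycle $Z$ of codimension $q$ on $X$ whose components are flat over $S$ and whose fibres $Z_s$ are homologically trivial. It defines a normal function $\nu$, that is, a section of $J(H)$, and an extension of variations
$$0\to H\to H^Z\to \mathbf Q\to 0 .$$
In the Zariski closure of the monodromy group of $H^Z$, the elements acting trivially on $H$ are the translations by a subspace $H_\nu\subset H$. This subspace is a subvariation of Hodge structure [An].

The monodromy of $H^Z/H_\nu$ is reductive, so this local system splits. The theorem of the fixed part [SZ] then shows that *modulo $J(H_\nu)$, a nonzero multiple of $\nu$ is a constant section of the fixed part*. This is the form of the theorem of the kernel that we need.

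**Theorem 1.** *Let $S$ be a curve.*

*1) If $Z_s$ is torsion in $CH^q(X_s)$ for infinitely many $s\in S(\mathbf C)$, then either $\nu$ is torsion, or a nonzero multiple of $\nu$ lies in a subfamily of $J(H)$ which is an elliptic scheme over $S$.*

*2) Let $H'\subset H$ be a subvariation of rank $2h\ge4$ with absolutely irreducible monodromy. Let $Z_1,\dots,Z_r$, with $r\le h$, be families of cycles whose normal functions lie in $J(H')$ and are linearly independent. Then $Z_{1,s},\dots,Z_{r,s}$ are linearly independent in $CH^q(X_s)\otimes\mathbf Q$ for all but finitely many $s\in S(\mathbf C)$.*

The elliptic case does occur in higher codimension. Laga and Shnidman [LS] found it for the Ceresa cycles of bielliptic Picard curves.

&nbsp;

Now let $K$ be a finite extension of $\mathbf Q_p$, and let $S$ be a smooth geometrically connected $K$-variety of dimension $n$. Call a $\mathbf Q_p$-local system $\mathbf L$ on $S$ *geometric* if it is de Rham and is a successive extension of direct summands of sheaves $R^jf_*\mathbf Q_p(i)$, with $f$ smooth and projective. Sums, tensor products, duals, and symmetric and exterior powers of geometric systems are geometric.

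For $s\in S(\bar K)$, let $G\subset GL(\mathbf L_s)$ be the Zariski closure of the image of $\pi_1(S_{\bar K},s)$, and let $\mathfrak g$ be its Lie algebra. A *Tate class* at $s$ is a vector $\eta\in\mathbf L_s$ fixed by an open subgroup of the Galois group of $K(s)$. Then $\mathfrak g\eta$ is a de Rham representation of that subgroup, and we put
$$c(\eta)=\dim\, D_{dR}(\mathfrak g\eta)/F^0 .$$
This is the expected number of conditions for the class to remain in $F^0$. We call $s$ *atypical* if it has a Tate class with $c(\eta)>n$.

A *Gauss point* $x$ of $S$ is an absolute value on $K(S)$, extending that of $K$, whose residue field has transcendence degree $n$ over $\mathbf F_p$. A sequence $s_i\in S(\bar K)$ *tends to* $x$ if every $g\in K(S)$ is defined at almost all $s_i$ and $|g(s_i)|\to|g|_x$.

**Theorem 2.** *Let $\mathbf L$ be geometric. No sequence of atypical points tends to a Gauss point. In particular, for any flat $\mathcal O_K$-model of $S$ of finite type, the reductions of the integral atypical points are not Zariski dense in any component of the special fibre.*

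The condition $c(\eta)>n$ cannot be weakened. The CM points of a modular curve have $c(\eta)=n=1$, and their reductions are dense.

**Corollary.** *Let $p$ be any prime.*

*a) For $g\ge 3$, there is a dense open subset of $M_g\otimes\bar{\mathbf F}_p$ such that every curve over $\bar{\mathbf Q}_p$ reducing into it has canonical Ceresa cycle of infinite order.*

*b) For $m\ge2$ and $d$ large, there is a dense open set of hypersurfaces of dimension $2m$ and degree $d$ over $\bar{\mathbf F}_p$, none of whose lifts to hypersurfaces over $\bar{\mathbf Q}_p$ has an algebraic cycle with nonzero primitive class in $H^{2m}$.*

*c) In a Lefschetz pencil of surfaces of degree at least $5$ in $\mathbf P^3$ over $\bar{\mathbf Q}_p$, the parameters of the members of Picard number greater than one lie in finitely many residue classes.*

&nbsp;

We begin with Theorem 2, for which we need two results from $p$-adic Hodge theory. Write $B=B_{dR}(\mathbf C_p)$, and let $\varpi$ generate the kernel of $\theta:A_{\inf}(\mathcal O_{\mathbf C_p})\to\mathcal O_{\mathbf C_p}$.

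**(A)** ([Sch], §§6–8; [LZ]; [DLLZ], Theorem 1.1.) A local system on $S$ is de Rham as soon as its stalk at one closed point is. To a de Rham system $\mathbf L$ one attaches a filtered algebraic vector bundle $M$ with regular integrable connection. This is an exact tensor functor, compatible with restriction to points. For $f$ smooth and projective it takes $R^jf_*\mathbf Q_p$ to the Gauss–Manin connection. Moreover
$$H^0(S_{\bar K},\mathbf L)\otimes B= H^0_{dR}(S,M)\otimes_K B. \tag{1}$$

Let $\mathrm{Spa}\,R\subset S^{an}$ be a connected affinoid, finite étale over a rational subset of the unit torus with coordinates $z_1,\dots,z_n$. Let $\bar R\supset\bar K$ be the completion of its universal finite étale cover, and put $L=\mathbf L(\bar R)$. Set
$$\mathcal{OB}^+=B^+_{dR}(\bar R)[[X_1,\dots,X_n]],\qquad X_j=z_j-[z_j^\flat],\qquad \mathcal{OB}=\mathcal{OB}^+[1/\varpi].$$
Filter $\mathcal{OB}$ by the order along $\mathfrak m=(\varpi,X_1,\dots,X_n)$, and let $\partial/\partial z_j$ act as $\partial/\partial X_j$. There is a filtered, Galois equivariant isomorphism
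$$L\otimes\mathcal{OB}=M\otimes_R\mathcal{OB}, \tag{2}$$
under which the elements of $L$ are horizontal. A continuous homomorphism $y$ from $\bar R$ to a complete algebraically closed field $C$ specializes (2) to the ring $\mathcal{OB}_y=B_{dR}^+(C)[[X]][1/\varpi]$.

**(B)** ([Hy]; [Br], §2.) Let $x\in\mathrm{Spa}\,R$ be a Gauss point at which the $z_j$ have algebraically independent residues. Let $\mathcal H$ be the completion of $K(S)$ at $x$, let $\Gamma$ be its absolute Galois group, and let $y:\bar R\to\widehat{\bar{\mathcal H}}$ lie over $x$. The invariants of $\Gamma$ in $\mathrm{gr}^j\mathcal{OB}_y$ are $\mathcal H$ for $j=0$, and vanish for $j\ne0$. For every finite dimensional continuous $\mathbf Q_p$-representation $V$ of $\Gamma$,
$$\sum_j\dim_{\mathcal H}\mathrm{Hom}_\Gamma(V,\mathrm{gr}^j\mathcal{OB}_y)\le\dim V. \tag{3}$$

In the next three lemmas $\mathbf L$ is geometric.

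**Lemma 1.** *Let $\mathcal N\subset M$ be a subbundle stable under the connection. There is a subspace $N\subset L\otimes B$, stable under geometric monodromy, with $\mathcal N\otimes\mathcal{OB}=N\otimes_B\mathcal{OB}$. Likewise $\mathcal N_s\otimes B\subset\mathbf L_s\otimes B$ is $G$-stable for each $s\in S(\bar K)$.*

*Proof.* Let $l$ be the rank of $\mathcal N$. The connection $\det\mathcal N\subset\Lambda^lM$ has rank one, so it embeds in a Gauss–Manin connection. It therefore has finite order $e$, by [D1], 4.2.8. Hence the line $(\det\mathcal N)^{\otimes e}$ in $(\Lambda^lM)^{\otimes e}$ is spanned by a global horizontal section.

By (1), this section is an element of $(\Lambda^lL)^{\otimes e}\otimes B$ fixed by geometric monodromy. It gives the coordinates of $\mathcal N$ in a projective embedding of the Grassmannian. So $\mathcal N$ comes from a $B$-point of the Grassmannian which is fixed by monodromy. $\square$

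**Lemma 2.** *Suppose $F^{-w}M=M$, and let $y$ be as in* (B). *If $\lambda:L\to\mathcal{OB}_y$ is linear and $\Gamma$-equivariant, then $\lambda(L)\cap\mathrm{Fil}^{w+1}=0$.*

*Proof.* Put $L'=\lambda^{-1}(\mathrm{Fil}^{w+1})$. If $\lambda(L')\neq0$, then $\lambda$ induces a nonzero equivariant map $L'\to\mathrm{gr}^j\mathcal{OB}_y$ for some $j>w$.

By (2) and (B),
$$\mathrm{Hom}_\Gamma(L,\mathrm{gr}^j\mathcal{OB}_y)=(\mathrm{gr}^{-j}M)^\vee\otimes\mathcal H .$$
So these spaces vanish for $j>w$, and (3) is an equality for $L$. Applying (3) to $L'$ and to $L/L'$, and counting dimensions, we see that every equivariant map $L'\to\mathrm{gr}^j\mathcal{OB}_y$ extends to $L$. This is a contradiction. $\square$

A Tate class $\eta$ at $s$ defines a vector $v\in F^0M_s$, with coordinates in $\bar K$. Let $\tilde v$ be the formal horizontal section of $M$ through $v$. If $P$ is a section of $M^\vee$ near $s$, then $P(\tilde v)$ is a formal power series at $s$.

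**Lemma 3.** *Suppose $F^{-w}M=M$ with $w\geq 0$, and let $P$ be a rational section of $M^\vee$. Let $s_i$ tend to a Gauss point $x$, and let $\eta_i$ be a Tate class at $s_i$. Then for all large $i$, the series $P(\tilde v_i)$ either is zero or vanishes to order at most $w$.*

*Proof.* Suppose not. After passing to a subsequence, every $P(\tilde v_i)$ is nonzero and has order greater than $w$.

Choose $z_1,\dots,z_n\in K(S)$ with algebraically independent residues at $x$. Along a subsequence, the reductions of $z_j(s_i)$ avoid two of the points $0,1,\infty$. After a Möbius change of each $z_j$, we may therefore assume $|z_j(s_i)|=1$.

Shrink $S$ so that $P$ is regular and $S$ is finite étale over an open set $\{g\ne0\}$ of the torus. For small $\epsilon$, the preimage of $\{|z_j|=1,\ |g|\ge\epsilon\}$ has a connected component $\mathrm{Spa}\,R$ containing $x$ and almost all $s_i$. By (2), $P$ gives a linear map $\lambda:L\to\mathcal{OB}$. We write $\lambda_y$ for its specialization at $y$.

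We claim that the kernel of $\lambda_y$ does not depend on $y$. Let $\mathcal N\subset M$ be the common kernel of $P$ and all its covariant derivatives. It is a subbundle stable under the connection. The elements of $L$ are horizontal, so differentiation with respect to the $X_j$ shows that $\lambda_y(\eta)=0$ if and only if $\eta\in\mathcal N\otimes\mathcal{OB}_y$. By Lemma 1 this means that $\eta$ lies in $L_0=L\cap N$, which proves the claim.

Lift $s_i$ to $y_i:\bar R\to\mathbf C_p$, so that $\eta_i\in L$. The elements
$$z_j-z_j(s_i)=X_j+\big([z_j^\flat]-z_j(s_i)\big)$$
lie in $\mathfrak m$, and may replace the $X_j$ as variables of the power series ring. Setting them equal to zero in (2) gives the comparison isomorphism at $s_i$. Since $\eta_i$ is horizontal, $\lambda_{y_i}(\eta_i)$ is the series $P(\tilde v_i)$ in these variables. Thus $\eta_i\notin L_0$, and
$$\lambda_{y_i}(\eta_i)\in\mathrm{Fil}^{w+1}. \tag{4}$$
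Let $L_1$ be a $\mathbf Z_p$-lattice in a complement of $L_0$. We may change $\eta_i$ by an element of $L_0$ and by a scalar without losing (4). So we may assume that $\eta_i\in L_1\setminus pL_1$, and that the $\eta_i$ converge to some $\eta\in L_1\setminus pL_1$.

It remains to pass to the limit in (4). Choose $a$ with $\varpi^a\lambda(L)\subset\mathcal{OB}^+$, and put $m=w+1+a$. After multiplication by a power of $p$, the map $\varpi^a\lambda$ induces a $\mathbf Z_p$-linear map
$$\Lambda:L_1\to A_{\inf}(\bar R^\circ)[X]/\mathfrak m^m .$$
The rings $A_{\inf}/\varpi^j$ have no $p$-torsion. So (4) says that $y_i$ sends $\Lambda(\eta_i)$ to zero.

Together the $y_i$ map $\bar R^\circ$ to $O=\prod_i\mathcal O_{\mathbf C_p}$. Tilting and Witt vectors commute with products, so $A_{\inf}(O)=\prod_iA_{\inf}(\mathcal O_{\mathbf C_p})$. Write $\eta_i=\sum_l c_{il}e_l$ in a basis of $L_1$, and put $c_l=(c_{il})_i\in\prod_i\mathbf Z_p$. Then
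$$\sum_l c_l\,\Lambda(e_l)=0\quad\text{in } A_{\inf}(O)[X]/\mathfrak m^m. \tag{5}$$

The limit of absolute values along a nonprincipal ultrafilter is a multiplicative seminorm on $O[1/p]$. It gives a homomorphism $O\to\mathcal O_C$, with $C$ complete and algebraically closed. The induced map on $A_{\inf}$ sends each element of $\prod\mathbf Z_p=W(\prod\mathbf F_p)$ to its limit along the ultrafilter. The composite $y:\bar R\to C$ lies over $x$, because $s_i$ tends to $x$. So (5) gives $\lambda_y(\eta)\in\mathrm{Fil}^{w+1}$.

The image of $y$ lies in $\widehat{\bar{\mathcal H}}\subset C$. Since $\varpi$ is a uniformizer of $B^+_{dR}$ for both fields, we may replace $C$ by $\widehat{\bar{\mathcal H}}$. Lemma 2 now gives $\lambda_y(\eta)=0$. Hence $\eta\in L_0$, which is false. $\square$

&nbsp;

We can now prove Theorem 2. Suppose that $s_i$ tends to a Gauss point, and that $\eta_i$ is a Tate class at $s_i$ with $c(\eta_i)\ge n+1$. Shrink $S$ so that it is affine and has étale coordinates, with derivations $\partial_1,\dots,\partial_n$.

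View the $v_i$ as points of the total space of $F^0M$. After passing to a subsequence, they lie on an irreducible closed $K$-subvariety $Y$, every proper closed subset of which contains only finitely many of them. Then $Y$ dominates $S$. Let $d$ be the dimension of its generic fibre.

Let $\mathcal A_D$ be the bundle of polynomial functions of degree at most $D$ on $M$. It is dual to the bundle attached to $\mathrm{Sym}^D(\mathbf Q_p\oplus\mathbf L)$. Let $\mathcal I_D\subset\mathcal A_D$ consist of the functions vanishing on $Y$. Put
$$\mathcal I^{(j)}_D=\{P:\ \partial^\alpha P\in\mathcal I_D\text{ for }|\alpha|<j\},\qquad \mathcal J_D=\bigcap_j\mathcal I_D^{(j)} .$$
By the Leibniz rule these are $\mathcal O_S$-submodules, and the map $P\mapsto(\partial^\alpha P\bmod\mathcal I_D)_{|\alpha|=j}$ is $\mathcal O_S$-linear on $\mathcal I_D^{(j)}$.

Fix $b\ge0$ with $F^{-b}M=M$. Since $\mathcal A_D/\mathcal I_D$ has rank $O(D^d)$, we get
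$$\mathrm{rank}\ \mathcal A_D/\mathcal I_D^{(bD+1)}=O(D^{d+n}). \tag{6}$$

On the other hand $\mathcal J_D$ is stable under the connection, so it is a subbundle. Fix $i$ such that $Y\to S$ is smooth at $v=v_i$, and write $s=s_i$ and $\eta=\eta_i$. By Lemma 1, the space $\mathcal J_{D,s}\otimes B$ is $G$-stable. Its elements therefore vanish on the image of the action map
$$G_B\times (Y_s)_B\to M_s\otimes B .$$
The image of the differential of this map at $(1,v)$ is
$$\big(D_{dR}(\mathfrak g\eta)+T_vY_s\big)\otimes B .$$
As $T_vY_s\subset F^0M_s$, this space has dimension at least $d+c(\eta)$. The source is smooth at $(1,v)$, so the image of the action map has dimension at least $d+n+1$. It follows that
$$\mathrm{rank}\ \mathcal A_D/\mathcal J_D\ \ge\ \binom{D+d+n+1}{d+n+1}. \tag{7}$$

For large $D$, (6) and (7) provide a section $P$ of $\mathcal I_D^{(bD+1)}$ which is not in $\mathcal J_D$. The Taylor coefficients of $P(\tilde v_i)$ are the numbers $(\partial^\alpha P)(v_i)/\alpha!$. They vanish for $|\alpha|\le bD$, and for large $i$ they do not all vanish. This contradicts Lemma 3, applied with $w=bD$ to the Tate classes $(1,\eta_i)^D$ of $\mathrm{Sym}^D(\mathbf Q_p\oplus\mathbf L)$.

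For the last assertion of the theorem, we may replace the model by its normalization. If the reductions were dense in a component of the special fibre, we could choose a sequence whose reductions eventually leave every proper closed subset of that component. This sequence would tend to the Gauss point defined by the component. Theorem 2 is proved.

&nbsp;

Next we attach Tate classes to cycles. Suppose that $X\to S$ and finitely many families of cycles are defined over $K$, and fix an embedding $K\subset\mathbf C$. Let $T$ be the union of the supports of the cycles, and put $V=X\setminus T$.

We may shrink $S$ and pass to a finite cover. This does not change the spaces $H_\nu$, and a sequence tending to a Gauss point has a subsequence which lifts to another such sequence. So we may assume that $V\to S$ has a relative normal crossing compactification, and that the components of $T$ have distinct, geometrically integral fibres.

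Let $E$ be the $\mathbf Q$-space of combinations of these components with homologically trivial fibres. Let $\mathbf L$ be the local system with stalks $H^{2q-1}(V_s,\mathbf Q_p(q))$. The localization sequence reads
$$0\to H\otimes\mathbf Q_p\to\mathbf L\to E\otimes\mathbf Q_p\to0, \tag{8}$$
and there are similar sequences in Betti and de Rham cohomology. The stalks of $\mathbf L$ are de Rham [Be], so $\mathbf L$ is geometric.

In the Zariski closure of the Betti monodromy group, the elements acting trivially on $H$ form a subspace $U\subset\mathrm{Hom}(E,H)$. If $e\in E$ has normal function $\nu$, then $U(e)=H_\nu$.

**Lemma 4.** *If $e_s=0$ in $CH^q(X_s)\otimes\mathbf Q$, where $s\in S(\bar K)$, then $e$ lifts to a Tate class $\eta\in\mathbf L_s$, and $c(\eta)\ge\frac12\,\mathrm{rank}\,H_\nu$.*

*Proof.* The obstruction to lifting $e$ to a Galois invariant vector in (8) is the $p$-adic Abel–Jacobi class of $e_s$ ([J], §9). This class vanishes over a finite extension of $K(s)$, which gives $\eta$.

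The space $\mathfrak g\eta$ contains $U(e)\otimes\mathbf Q_p=H_\nu\otimes\mathbf Q_p$, and this subspace is Galois stable. A polarization of $H$ coming from a relatively ample class is nondegenerate on the Hodge substructure $H_\nu$. So $H_\nu\otimes\mathbf Q_p$ has a perfect equivariant pairing with values in $\mathbf Q_p(1)$. Hence $F^0$ has half the dimension of $D_{dR}(H_\nu\otimes\mathbf Q_p)$. $\square$

The Corollary now follows from Theorem 2.

For a), take a level cover of $M_g$ of level prime to $p$. The Ceresa normal function has $H_\nu\simeq\Lambda^3H_1/H_1$ as a local system [Ha]. Lemma 4 applies, and $\frac12\big(\binom{2g}3-2g\big)>3g-3$ for $g\ge3$.

For b) and c), take for $\mathbf L$ the primitive part of $H^{2m}(m)$, with $m=1$ in c). The group $G$ contains the special orthogonal group ([D2], 4.4). A nonzero Tate class therefore has $\mathfrak g\eta=\eta^\perp$, and
$$c(\eta)=\sum_{j<m}h^{j,2m-j}.$$
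In c) this is at least $4$, while $n=1$. In b), as $d$ grows, we have $n\sim d^{2m+1}/(2m+1)!$ and $h^{1,2m-1}\sim(2^{2m+1}-2m-2)\,n$. So $c(\eta)>n$ for large $d$.

&nbsp;

To prove Theorem 1 we must also control the points which stay inside a residue disc. Let $S$ be a curve over $\mathbf Q_p$, and keep the notation of (8). We say that the family has *good logarithmic reduction* if the following two conditions hold.

(i) $S$ is the generic fibre of the complement of an étale divisor $\partial$ in a smooth proper curve $\bar S$ over $\mathbf Z_p$.

(ii) $V\to S$ extends to a projective morphism $W\to\bar S$, with $W$ smooth over $\mathbf Z_p$. The complement of $V$ extends to a relative normal crossing divisor on $W$. The morphism is log smooth for this divisor and $\partial$, and its fibres are reduced.

From now on $M$ is the logarithmic Gauss–Manin bundle of $W/\bar S$ in degree $2q-1$, twisted by $q$. Let $\mathcal D$ be a residue disc of $\bar S$. Choose a parameter $z$ on it, defined over an unramified extension, which vanishes at the point of $\partial$ in $\mathcal D$ if there is one. We use the semistable comparison theorem in the following form.

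**(C)** ([BO]; [HK], §5; [F]; [Be]; [DN].) The fibre $M_0$ at $z=0$ is the log crystalline cohomology of the reduction. It carries a Frobenius $\varphi$ and a nilpotent operator $N$, the residue of the connection. Each vector of $\ker N$ extends uniquely to a horizontal section on all of $\mathcal D$. For $s\in\mathcal D\cap S(\bar{\mathbf Q}_p)$, the representation $\mathbf L_s$ is semistable, and its $(\varphi,N)$-module is $M_0$, up to unramified extension of scalars. The Hyodo–Kato isomorphism $M_0\otimes\bar{\mathbf Q}_p\simeq M_s$ sends a vector of $\ker N$ to the value at $s$ of its horizontal extension. These identifications respect (8).

**Lemma 5.** *Assume good logarithmic reduction, and let $E'\subset E$ be a subspace with the following property:*

$(\dagger)$ *for any independent $e_1,\dots,e_m\in E'$ and any $s\in S(\mathbf C)$, there is $u\in U\otimes\mathbf C$ such that $u(e_1),\dots,u(e_m)$ are independent in $H_{s,\mathbf C}/F^0$.*

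*Then a closed disc of radius less than one in $\mathcal D$ contains only finitely many points $s$ at which the map $E'\to CH^q(X_s)\otimes\mathbf Q$ is not injective.*

*Proof.* The part of $M$ corresponding to $H$ is an $F$-isocrystal, pure of weight $-1$ on the reduction of $S$ [KM]. By Crew's weight–monodromy theorem ([Cr], 10.8), the kernel of $N$ on its fibre at $z=0$ has weights at most $-1$. This kernel therefore contains no nonzero vector fixed by $\varphi$, over any unramified extension. So each $e\in E$ has at most one lift to $M_0\otimes\mathbf Q_p^{ur}$ with $\varphi=1$ and $N=0$. When this lift exists, let $\xi_e$ be its horizontal extension to $\mathcal D$. It depends linearly on $e$.

Suppose that $e_s=0$ in $CH^q(X_s)\otimes\mathbf Q$ for some $s\in\mathcal D$. By Lemma 4 and (C), the section $\xi_e$ exists and $\xi_e(s)\in F^0M_s$.

Let $e_1,\dots,e_m$ be a basis of the span of all the $e\in E'$ which vanish at some point of $\mathcal D$. Then $\xi_{e_1}\wedge\dots\wedge\xi_{e_m}$ is an analytic section of $\Lambda^m(M/F^0)$ on $\mathcal D$, and it vanishes at all the points in question. If there are infinitely many of them in a closed subdisc, it vanishes identically.

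Expand the $\xi_{e_j}$ at a point $s_0\in\mathcal D\cap S(\bar{\mathbf Q}_p)$, and extend our embedding to $\bar{\mathbf Q}_p\subset\mathbf C$. We obtain germs $\xi_j$ of complex horizontal sections which lift the $e_j$ and are everywhere dependent modulo $F^0$. By analytic continuation, the vectors $\gamma\xi_j(s_0)$ are dependent modulo $F^0$ for every $\gamma$ in the monodromy group. The same then holds for every $\gamma$ in its Zariski closure.

In particular the vectors $\xi_j(s_0)+t\,u(e_j)$ are dependent modulo $F^0$ for all $t\in\mathbf C$ and all $u\in U\otimes\mathbf C$. The coefficient of $t^m$ in their exterior product contradicts $(\dagger)$. $\square$

&nbsp;

We turn to Theorem 1. In case 1), suppose first that $H_\nu$ has rank at least $4$, and put $E'=\mathbf QZ$. Property $(\dagger)$ holds because a nonzero Hodge structure of weight $-1$ is not contained in $F^0$.

In case 2), let $E'$ be the span of the $Z_j$. The image of $U$ in $\mathrm{Hom}(E',H')$ is stable under monodromy. If it were a proper subspace, absolute irreducibility would give a nonzero $e\in E'$ with $U(e)=0$. The normal function of $e$ would then be torsion by the theorem of the kernel, since $H'$ has no fixed part. This is excluded, so the image is all of $\mathrm{Hom}(E',H')$. As $r\le h$, property $(\dagger)$ follows.

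In both cases $U(e)$ has rank at least $4$ for every nonzero $e\in E'$. Let $\Sigma$ be the set of points $s$ at which $E'\to CH^q(X_s)\otimes\mathbf Q$ is not injective. We show that $\Sigma$ is finite.

After shrinking $S$ and passing to a finite cover, semistable reduction [KKMS] gives a compactification $W\to\bar S$ as in (ii), over $\mathbf C$. Spread everything out over a finitely generated subring $A\subset\mathbf C$, with fraction field $k$, so that (i) and (ii) hold over $A$. Every point of $\Sigma$ is algebraic over $k$. Otherwise some nonzero $e\in E'$ would be torsion in the geometric generic fibre, and we would have $U(e)=0$. The relations between cycles at the points of $\Sigma$ already hold over $\bar k$.

By Cassels' theorem [Ca], $A$ embeds in $\mathbf Z_p$ for some prime $p$. Extend this embedding to $\bar k\subset\bar{\mathbf Q}_p$, and choose the embedding $\bar{\mathbf Q}_p\subset\mathbf C$ to be the identity on $\bar k$. The family now has good logarithmic reduction.

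If $\Sigma$ were infinite, it would contain a sequence of distinct points of one of three kinds:

- the points lie in distinct residue discs;
- they lie in one residue disc, and $|z(s_i)|\to1$;
- they lie in one closed disc of radius less than one.

Lemma 5 excludes the third kind. A sequence of either of the first two kinds tends to the Gauss point of the special fibre of $\bar S$. Its points are atypical by Lemma 4, so Theorem 2 excludes it. Hence $\Sigma$ is finite. This proves 2), and shows that $H_\nu$ has rank $0$ or $2$ under the hypothesis of 1).

It remains to finish 1). Modulo $J(H_\nu)$, a multiple of $\nu$ is constant. It is torsion at one point, so it is torsion. Thus a nonzero multiple of $\nu$ lies in $J(H_\nu)$, and we are done if $H_\nu=0$.

Otherwise $H_\nu$ has Hodge types $(a,-1-a)$ and $(-1-a,a)$, for some $a\ge0$. Suppose $a\ge1$. Then $F^0=F^{-1}$ on the extension of $\mathbf Q$ by $H_\nu$ defined by this multiple of $\nu$. By Griffiths transversality $F^0$ is flat, so it is stable under the translations by $H_\nu$. This forces $H_\nu\subset F^0$, which is impossible. Hence $a=0$, and $J(H_\nu)$ is an elliptic scheme. Theorem 1 is proved.

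&nbsp;

*Remark.* Two things are not proved here. First, Theorem 1 concerns torsion in the Chow group, which enters through the $p$-adic Abel–Jacobi map. It says nothing about points where only the complex invariant $\nu(s)$ is known to be torsion. Second, Theorem 2 is weaker than Zariski non-density in characteristic zero, since infinitely many atypical points could lie in one residue disc. Lemma 5 rules this out for cycles over a curve, because there the Frobenius-fixed lifts are few enough. For Noether–Lefschetz loci they need not be.

&nbsp;
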